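# Localization of elastic waves at all frequencies in two-dimensional heterogeneous media

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the staggered-grid elastic wave equation in two dimensions (2D), with independent, uniformly distributed Lamé coefficients. Simulations of this model left open whether it has a mobility edge. We prove that it has none. For arbitrarily small nonzero disorder widths, and at every frequency inside the band, a fractional moment of the Green function decays exponentially. The minimum positive Lyapunov exponent of a wide strip is bounded below independently of the width. Almost surely the spectrum is pure point, with exponentially decaying modes.

## I. INTRODUCTION

Elastic waves are the main probe of the interior of rock and of composite materials. If multiple scattering localizes them, they carry information only over a finite distance. For scalar waves, scaling theory predicts that this always happens in 2D.¹ Elastic waves are more delicate, because they have two polarizations, and one of them may escape scattering altogether.

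A renormalization-group (RG) analysis predicted a delocalized regime in 2D media with random Lamé coefficients.² Sepehrinia, Rahimi Tabar, and Sahimi tested this by transfer-matrix simulations.³ Their data suggested localization, but could not rule out a mobility edge at low frequencies. They also showed that a band of extended shear waves does exist when the shear modulus is constant. Later numerical work has addressed three dimensions⁴ and resonator arrays.⁵ The established rigorous methods require strong disorder or frequencies near a band edge.⁶˒⁷ A recent OpenAI preprint⁸ reports pure point spectrum for the scalar 2D Anderson model at every disorder strength. It does not treat vector waves, and does not assert exponential decay of the eigenfunctions.

In this paper we prove exponential localization at all frequencies for the 2D model of Ref. 3.

Sections III and IV follow the strategy outlined in Ref. 8, although none of its theorems is assumed. We take from it Lemma 1 and the following ideas: a hierarchy of rare resonant cells, screening at a fixed stage of the hierarchy, and an analytic test that combines a first variation with logarithmic capacity. The elastic problem requires its own resonator, and a proof that the resonator detects incoming waves of every polarization. These are the main model-specific steps.

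Section II describes the model and states the theorem. Section III bounds the conductance, and Sec. IV shows that it vanishes at large scales. Localization is deduced in Sec. V, and Sec. VI is a summary. The Appendix constructs the resonant cells.

## II. MODEL AND GOVERNING EQUATIONS

Rotated by 45°, the staggered grid is a square lattice of *nodes*, each carrying one displacement component ξ. Its plaquettes form a checkerboard. Normal strains live on the black plaquettes and shear strains on the white ones. Squares and distances |·| refer to the maximum norm of the rotated lattice.

Let A and B be the differences of ξ along the two diagonals of a plaquette. A black plaquette has two *elements*, with strains A+B and A−B and moduli λ+μ and μ. A white plaquette has one, with strain A+B and modulus μ. Let D map displacements to strains, and let a be the diagonal matrix of moduli. At unit density the wave equation is

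$$H\xi=\Omega\xi,\qquad H=D^{\rm T}aD,\qquad \Omega=\omega^2 .$$

The Lamé coefficients at all the grid points are independent, and uniform on $[\lambda_0-W_\lambda,\lambda_0+W_\lambda]$ and $[\mu_0-W_\mu,\mu_0+W_\mu]$. We assume

$$W_\lambda>0,\qquad 0<W_\mu<\mu_0,\qquad W_\lambda+W_\mu<\lambda_0+\mu_0 .$$

Then $0\le H\le\Omega_{\max}=8(\lambda_0+W_\lambda+2\mu_0+2W_\mu)$.

The stress φ = aDξ satisfies (T−V)φ = 0, where $T=DD^{\rm T}$ and $V_e=\Omega/a_e$. For a finite set X of plaquettes, let $G=G_X$ be the inverse of T−V restricted to X. It exists almost surely.

**Theorem.** *For every $\Omega\in(0,\Omega_{\max})$ there are positive constants s, c, C, M₀ such that:*

*(a) $\mathbb E|G_X(e,e')|^s\le Ce^{-c|e-e'|}$ whenever X contains all the plaquettes within distance |e−e′| of e.*

*(b) On every periodic strip of width M ≥ M₀, all the Lyapunov exponents satisfy |γ| ≥ c.*

*Moreover, H almost surely has pure point spectrum, and its exponentially decaying eigenvectors span ℓ².*

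Fix Ω. Choose interior values λ\*, μ\* and q ∈ πℚ with Ω = 8(λ\*+2μ\*)sin²(q/2), and let V\* be the corresponding potential. The V's of a plaquette have a bounded joint density. Fix h ≤ 1/2 such that this density is bounded below on the cube |V−V\*| ≤ 3h.

We allow absorption, Im V ≥ 0, and use four elementary facts.

*Power balance.* For any source p,

$$\sum_e {\rm Im}V_e\,|(Gp)_e|^2={\rm Im}\,p^*Gp. \tag{1}$$

*Averaging.* We have $\int{\rm Im}\,G(e,e)\,d\,{\rm Re}V_e\le\pi$. For s < 1, averaging over the plaquettes of e and e′ alone gives⁶

$$\mathbb E|G(e,e')|^s\le C_s. \tag{2}$$

*Cutoffs.* For a function η, and any system $\bar G$ that agrees with G near the support of η,

$$[\eta,G]=G[T,\eta]G,\qquad \eta G=\bar G\,(\eta+[T,\eta]G). \tag{3}$$

*Nine-point rule.* If (T−V)φ = p and $\xi=D^{\rm T}\varphi$, then Dξ = Vφ+p, so $\xi=D^{\rm T}V^{-1}(D\xi-p)$. At each node this equation involves a 3×3 array of nodes. The four corner coefficients are bounded away from zero, since Re(1/V) is. Hence any corner is determined by the other eight nodes and p.

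## III. SCATTERING-MATRIX CALCULATIONS

### A. Closing a port

An open *port* j of strength $\sigma_j$ adds $i\sigma_j$ to V at an element $e_j$. Let Y have the columns $\sqrt{\sigma_j}\,\delta_{e_j}$. By Eq. (1), the matrix $S=1+2iY^{\rm T}GY$ is symmetric and unitary. For a real function f of position, put

$$Q_j(f)=\sum_l|S_{jl}|^2(f_l-f_j)^2,\qquad Q(f)=\tfrac12\sum_jQ_j(f).$$

If f takes only the values 0 and 1, then Q(f) is the Landauer conductance between the two groups of ports.

Fix a smooth function 0 ≤ ϖ ≤ 1, supported in [−h,h] and equal to 1 near 0. For σ ≤ h, let $\nu_\sigma$ be the law with density proportional to ϖ(t)σ/(t²+σ²). To *close* a port is to replace iσ by an independent real t with law $\nu_\sigma$.

**Lemma 1** (Ref. 8). *Closing port j raises the mean of Q(f) by at most $C\kappa_jQ_j(f)$, where $\kappa_j=\min(1,1/|G(e_j,e_j)|)$.*

*Proof.* Write $G(e_j,e_j)=1/(\zeta-i\sigma)$, with Im ζ ≤ 0. Let S′ be the block of S on the other ports, and let u be the rest of column j. Closing replaces S′ by $S'+\gamma uu^{\rm T}$, where

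$$\gamma=\frac{(t-i\sigma)(\zeta-i\sigma)}{2i\sigma(\zeta-t)} .$$

Take $f_j=0$. Since $Q={\rm tr}(f^2-fSfS^*)$, the change in Q is

$$-2{\rm Re}(\gamma\,u^{\rm T}fS'^*fu)-|\gamma|^2(u^*fu)^2 .$$

Its mean is at most $2|\mathbb E\gamma|Q_j$. (If ζ is real, then u = 0.) The function m(w) = ∫ϖ(t)dt/(t−w) is bounded and Lipschitz in the lower half-plane. Partial fractions give

$$|\mathbb E\gamma|\le C|\zeta-i\sigma|\,\frac{|m(\zeta)-m(-i\sigma)|}{|\zeta+i\sigma|}\le C\min(1,|\zeta-i\sigma|).\qquad∎$$

### B. Decomposition of the disorder

Let Λ be a square of large even side L, with its two black corner plaquettes removed. Let osc f be the oscillation of f on Λ. The following lemma is proved in the Appendix.

**Lemma 2.** *There is a law for V on Λ, called the cell law, supported in |V−V\*| ≤ 3h and with density at most $e^{CL^3}$. It arises by closing one port, the root o. With the root open, for every fixed f and every fixed exterior of Λ (including its ports),*

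$$\mathbb E\,\kappa_oQ_o(f)\le e^{-cL}\big[\mathbb EQ_o(f)+({\rm osc}f)^2\big]. \tag{4}$$

*Suppose Λ is filled instead with any bounded random potential and ports for which $\mathbb E\,{\rm Im}\,G(e,e)\le e^{CL}$ on Λ. Then, with the same exterior, every port j in Λ satisfies*

$$\mathbb EQ_j(f)\le e^{C'L}\big[\mathbb EQ_o(f)+({\rm osc}f)^2\big]. \tag{5}$$

Let $L_n=2^nL_0$, with L₀ a large power of 2. We work on a torus of side $L_N$, divided into nested dyadic boxes. Boxes of *level* n, for 1 ≤ n ≤ N, have side $L_n$.

Write the law of each plaquette as a mixture of *types* n = 0,1,…,∞, where type n < ∞ has probability $c2^{-n}$.

- For type 0, $V_e=V_e^*+w_e+t_e$. Here $w_e$ is uniform on [−h,h], and $t_e$ is independent with law $\nu_h$. We regard $t_e$ as closing a *basic port*. At the black corners of level-1 boxes these ports are always closed.
- For 1 ≤ n < ∞, V is uniform on the cube |V−V\*| ≤ 3h.
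- Type ∞ has the remaining bounded density.

A level-n box is a *candidate* if its set Λ is entirely of type n. Distinct candidates are disjoint. On a candidate, split the uniform law into a multiple of the cell law and a remainder whose relative density lies in [1/2,2]. If the first alternative occurs, the box is a *cell*. A box is a cell with probability at least $e^{-CL_n^3}$, and a candidate with probability at most $e^{-cL_n^2}$. With all ports closed, we recover exactly the original medium.

Give each basic port an independent uniform label in [0,1]. Put θ₀ = 1, and $\theta_n=e^{-L_n^4}$ for n ≥ 1. In *state n*, the open ports are the basic ports with label at most $\theta_n$ and the roots of the cells of level at least n.

We also allow *probes*, which are additional ports on type-0 elements, with strengths at most 1 that depend only on e and $w_e$.

### C. Screening

For a set E of plaquettes, let ∂E be the support of $[T,1_E]$. The *ring* of radius k is the set k ≤ |x| ≤ 2k.

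**Lemma 3.** *Mark plaquettes independently, each with probability at least θ > 0, except possibly the black corners of level-1 boxes. With probability at least $1-Ce^{-ck}$, the ring of radius k contains ck disjoint nested belts $N_i$, surrounding the boundaries of nested sets $E_i$, such that*

$$\|\varphi\|_{\partial E_i}\le C\|\varphi\|_{{\rm marked}\,\cap N_i}+C\|(T-V)\varphi\|_{N_i}. \tag{6}$$

*This holds for all φ and all admissible V with bounded absorption. The constants depend on θ.*

*Proof.* At a node whose four plaquettes are marked, $\xi=D^{\rm T}\varphi$ is known. Suppose ξ is known on a rectangle of nodes, and the next row contains two consecutive known nodes. The nine-point rule then determines that entire row.

We now use the growth argument of bootstrap percolation.⁹ A square of side l fails to grow with probability at most $Ce^{-cl}$, so a small square grows forever with positive probability. For large l, therefore, a box of side l very likely contains a seed that reaches side √l. It is also very likely that every nearby row or column segment of length √l contains a known pair. Then ξ is determined, with bounded coefficients, on the concentric box of side 3l.

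These good boxes form a finitely dependent percolation with density close to 1. Domination by a product measure¹⁰ and the Peierls argument give ck well-separated good circuits, with the stated probability. ∎

Apply this in state n, marking the plaquettes whose basic ports are all open. Let a port inside the ring emit a wave φ, and let $P_i$ be the power absorbed outside $E_i$. This power equals the flux through $\partial E_i$, so

$$P_i\le C\|\varphi\|^2_{\partial E_i}\le C_n(P_{i-1}-P_{i+1}).$$

Thus $P_i$ and $\|\varphi\|_{\partial E_i}$ decay geometrically. In particular,

$$\mathbb E\sum_{|l-j|>k}|S_{jl}|^2\le C_ne^{-c_nk}. \tag{7}$$

By Eq. (3), on the same event, changing the medium outside the ring changes the entries of S inside it by at most $C_ne^{-c_nk}$.

Write $L_N=64r$ and set

$$F(x)=\min\{\max(|x|-3r,0),\,r\}.$$

This function has unit slope on four trapezoids, two in each lattice direction.

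**Lemma 4.** *For each n there are constants $d_n^1,d_n^2$ such that:*

*(i) In state n, $\mathbb EQ(F)/r^2\to g_n:=14(d_n^1+d_n^2)$ as r → ∞, with or without probes on the rings of radii r and 8r.*

*(ii) Let I be a level-m box in state n. Let $Q_I$ be the part of $Q(x_i)$ coming from pairs of ports in I. For each ε > 0, with probability tending to 1 as m → ∞, we have $Q_I\ge(d_n^i-\varepsilon)L_m^2$ for all exteriors of I.*

*Proof.* Divide the region into boxes of a large fixed level l. By Eq. (7), long jumps and the ports near box boundaries contribute $o_l(1)$ per unit area in mean. By the stability just noted, the remaining terms may be computed in the isolated boxes, with the same error. Apart from the negligible candidates of level above l, these boxes are independent and identically distributed. Let $d_n^i$ be a subsequential limit of their mean energy per unit area. Then (i) follows by summation, and (ii) by the law of large numbers. ∎

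### D. Removal of the ports

Let ‖∇f‖² be the lattice Dirichlet energy. Let each level-m box be in its own state, between 0 and m. Probes are allowed.

**Proposition 5.** *For nonrandom f,*

$$\mathbb EQ(f)\le C\|\nabla f\|^2, \tag{8}$$

*uniformly in the states, the probes, m, and N. If some boxes are advanced from state n to state m, then*

$$\mathbb EQ^{\rm after}(f)\le\mathbb EQ^{\rm before}(f)+\mathbb E\,\mathcal E(f), \tag{9}$$

*even if f depends on the initial S. Here ℰ is a nonnegative random quadratic form. For nonrandom f it satisfies $\mathbb E\mathcal E(f)\le\epsilon_n\|\nabla f\|^2$, where $\epsilon_n\to0$.*

*Proof.* In state 0, Eq. (8) follows from Eq. (7). Let ℰ(f) be the sum of the errors $C\kappa_jQ_j(f)$ over the successive closings. Then Eq. (9) follows from Lemma 1.

To pass from state n to state n+1, we close first a family of basic ports and then a family of level-n roots. For either family, give its members independent uniform clocks. Keep open those with clock below v, and lower v from 1 to 0. Put

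$$Z(v)=\mathbb EQ(f)+\|\nabla f\|^2,\qquad \Sigma(v)=\sum_j\mathbb E\big[1_{j\in{\rm family}}\,Q_j(f)\,\big|\,{\rm clock}_j<v\big].$$

Clearly Σ ≤ 2Z/v. The error accrues at a rate e(v), equal to CΣ(v) with the factors $\kappa_j$ inserted, and −Z′ ≤ e.

Each member j lies in the set Λ of a level-(n+1) box. The exterior of Λ has the same conditional law whether j is in the family or Λ is a cell. Indeed, the types are independent, and either event prevents all larger boxes containing Λ from being candidates. We may therefore apply Eq. (5). Its hypothesis holds by Eq. (1) at open basic ports and roots, and by averaging elsewhere.

All the level-(n+1) roots are open, so their energies sum to at most 2Q. Dividing by the probability of a cell gives

$$\Sigma(v)\le p\,e^{CL_n^3}Z(v),$$

where p bounds the probability that a given port belongs to the family.

For basic ports $p\le\theta_n$, so $e(v)\le\theta_ne^{CL_n^3}Z$. For roots, Eq. (4) gives

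$$e(v)\le Ce^{-cL_n}\min(1/v,\,e^{CL_n^3})\,Z .$$

Hence one step contributes at most $\theta_ne^{CL_n^3}+CL_n^3e^{-cL_n}$ to ∫(e/Z)dv. This is summable in n, and Gronwall's inequality proves both assertions. ∎

## IV. CONDUCTANCE

To *probe a ring* of radius k, replace $V_e$ by $V_e+z(h^2-w_e^2)$ on its type-0 elements, and take z = iτ with τ = K/k. We need two properties of this operation.

(P1) For real |z| ≤ τ, it is a smooth change of the variables $w_e$ that preserves [−h,h]. Each density changes by a factor 1+O(τ) of mean 1, and there are O(k²) variables. So the shifted and the original laws have mutual densities with second moments at most $e^{CK^2}$.

(P2) Apply Lemma 3 to the type-0 plaquettes with all $|w_e|\le h/2$, and let η be the average of the functions $1_{E_i}$. Then η = 1 inside the ring, η = 0 outside, and ‖[T,η]‖ ≤ C/k. On the support ∂ of the commutator,

$$\|\varphi\|_\partial\le C\tau^{-1/2}\|Y_{\rm probes}^{\rm T}\varphi\|+C\|(T-V)\varphi\|_{\rm ring}.$$

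This holds with probability at least $1-Ce^{-ck}$.

**Proposition 6.** *Probe the rings of radii r and 8r, and close all the other ports. The mean conductance between the rings tends to 0 as r → ∞.*

*Proof.* By Proposition 5, $g_n$ is bounded and $g_m\le g_n+C\epsilon_n$ for m ≥ n. So $g_n$ converges to some g. In state N, with overwhelming probability, only the probes are open. The conductance is $Q(F)/r^2$, so it suffices to show that g = 0.

Suppose g > 0. We choose constants ρ and then K. After that we take n, m, and r successively large. Write $L=L_m$ and R = 4ρ²L.

*Step 1: geometry.* In one direction $d_n^i\ge g/30$. In a corresponding trapezoid, place cr²/R² disjoint blocks of radius 4R, each centered on a level-m box I. In each block, advance to state m all the boxes that meet |x| ≤ R, except I. Leave everything else in state n. Call the result the intermediate state.

In a given block, subtract a constant so that F vanishes at the center. Let χ equal F on I, be uniformly Lipschitz, and vanish for |x| > 2L. Let $\tilde F$ be F truncated at ±4R. Using the bilinear form of Q, define

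$$\Psi=Q(\chi,\tilde F)={\rm tr}\,\chi(\tilde F-S\tilde FS^{-1}). \tag{10}$$

We claim that $\mathbb E|\Psi|\ge c_1L^2$, with c₁ independent of n.

*Step 2: the value with probes.* Probe the ring of radius ρL in this block. Let S(z) be the scattering matrix on the ports other than the probes. It is rational in z, contractive for Im z > 0, and unitary for real z. The trace in Eq. (10) defines Ψ(z). Put A = S(iτ), and let W be the transmission block from the probes to the other ports. Then

$${\rm tr}(1-A^*A)=\|W\|_2^2,$$

where ‖·‖₂ is the Hilbert–Schmidt norm.

With probability tending to 1, the advanced boxes contain no open ports besides the probes. The other ports then lie in I or in the outer region O. Take a logarithmic profile equal to 1 on the ring and 0 on I and O. Its Dirichlet energy is at most C/ln ρ. By Eq. (8), $\|W\|_2^2\le C/\ln\rho$ with probability at least 3/4.

By Eq. (3), $A_{OI}=-2iY_O^{\rm T}G[T,\eta]GY_I$. So (P2) gives $\|A_{OI}\|_2\le C\|W\|_2^2/K$.

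For large ρ we have |det A| ≥ 1/2 and ‖A⁻¹‖ ≤ 2. Inserting $A^{-1}=A^*+(1-A^*A)A^{-1}$ into Eq. (10) gives

$${\rm Re}\,\Psi(i\tau)\ge Q_I-CL^2\|W\|_2^2-CLR\|A_{OI}\|_2 .$$

Choose ρ and then K large, depending on g but not on n. By Lemma 4, with probability at least 1/2,

$$|\Psi(i\tau)|\ge Q_I/2\ge gL^2/100 .$$

*Step 3: the values at real shifts.* Work on this event. Let dν be the Cauchy measure of width τ on the real axis. Since ∫S dν = A, we have $\int\|S-A\|_2^2\,d\nu=\|W\|_2^2$. For real z,

$$|\Psi(z)|\le2Q_I+CLR\big(\|S-A\|_2^2+\|A_{OI}\|_2^2\big).$$

Thus ∫|Ψ|dν ≤ C₂|Ψ(iτ)|, with C₂ independent of n.

The function Ψ det S is bounded and analytic in the upper half-plane, and |det S| = 1 on the axis. Jensen's inequality gives

$$\int\ln|\Psi/\Psi(i\tau)|\,d\nu\ge-\ln2 .$$

The positive part of this integral is at most C₂, so its negative part is at most C₂+1. Consequently $|\Psi|\ge e^{-4(C_2+1)}|\Psi(i\tau)|$ outside a set of ν-measure 1/4. The interval [−τ,τ] has ν-measure 1/2. Hence for some nonrandom z in it, |Ψ(z)| ≥ cL² with probability at least 1/4. Property (P1) and the Schwarz inequality now prove the claim.

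*Step 4: lowering the energy.* Each block has a ring of radius 2R in state n. Screening by that ring, the Schwarz inequality, and Eq. (8) show that undoing the truncation of F changes Σ𝔼|Ψ| by $o_m(1)r^2$. Summing over the blocks b therefore gives

$$\sum_b\mathbb E|Q(\chi_b,F)|\ge c_3r^2,$$

with c₃ independent of n. In the intermediate state put

$$F'=F-t\sum_b{\rm sgn}\,Q(\chi_b,F)\,\chi_b .$$

The $\chi_b$ have disjoint supports, so $Q_j(F'-F)\le2t^2\sum_bQ_j(\chi_b)$ for every port j. Also $\sum_b\|\nabla\chi_b\|^2\le Cr^2$.

Apply Eq. (9) to F from state n to the intermediate state, and to F′ from there to state m. For t ≤ 1 this yields

$$r^{-2}\,\mathbb EQ^{{\rm state}\,m}(F')\le g_n+C\epsilon_n-2c_3t+Ct^2+o(1).$$

In state m, unitarity gives $Q(F'-F)\le2\sum_j(F'-F)_j^2$. Its mean is $o_m(1)r^2$, because the density of open ports is $o(L_m^{-2})$. So the left side above tends to g as r → ∞ and then m → ∞. Letting n → ∞ gives 0 ≤ −2c₃t+Ct², which is false for small t. ∎

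## V. RESULTS AND DISCUSSIONS

### A. Decay of the Green function

Let B be the square of radius $R=8^{2n+1}$ about an element e. Attach ports of strength 1 to its boundary layer. Probe, with K = 1, the rings of radii $r_j=8^{n+j}$ for j = 1,…,n. Except with probability $Ce^{-c\sqrt R}$, every ring has a cutoff $\eta_j$ as in (P2).

Working outward, replace each $i\tau_j$ by a real $z_j$, drawn from the Cauchy law of width $\tau_j$ conditioned on $|z_j|\le\tau_j$. Just before step j, let $Y_j$ denote the probes of ring j and $Y_O$ all the ports beyond them. Let $W_j$ be the transmission block between these two groups. Put

$$\alpha=Y_j^{\rm T}G\delta_e,\qquad\beta=Y_O^{\rm T}G\delta_e,\qquad P_j=\|\alpha\|^2+\|\beta\|^2 .$$

Equation (3) and (P2) give $\|\beta\|\le C\|W_j\|_2\|\alpha\|$. By the resolvent identity, step j replaces β by

$$\beta+\zeta W_j(1-\zeta S_{jj})^{-1}\alpha,\qquad\zeta=\frac{z_j-i\tau_j}{z_j+i\tau_j},$$

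where $S_{jj}$ is the reflection block of the ring.

The matrix $(1-\zeta S_{jj})^{-1}$ has positive real part in the unit disk. Kolmogorov's inequality and polarization bound the mean of $|x^*(1-\zeta S_{jj})^{-1}\alpha|^{1/2}$ on the circle by $C(\|x\|\|\alpha\|)^{1/2}$. Take x to be $W_j^*$ applied to a standard Gaussian vector, and average. We obtain a dimension-free bound of the kind used in Ref. 11:

$$\mathbb E_{z_j}P_{j+1}^{1/4}\le C\|W_j\|_2^{1/2}P_j^{1/4}. \tag{11}$$

Next we decouple the rings. For j < n, embed the annulus $r_j\le|x|\le16r_j$, with its two probed rings, in a torus filled elsewhere with fresh disorder. Let $\bar G$ be its Green function and $\bar g_j$ the conductance between the rings. We claim that

$$\|W_j\|_2^2\le C\bar g_j . \tag{12}$$

Put $\eta=\eta_{j+1}-\eta_j$. Extend the probe matrix of each of the two rings to $\tilde Y=(Y,\tau^{1/2}1_\partial)$. By Eq. (3) and (P2), both $\eta GY_j$ and $\eta GY_O$ equal $\bar G\tilde Y$ times a matrix of norm at most C. Let ϑ be the indicator of $|x|\le5r_j$. Then

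$$\tfrac12\|W_j\|_2=\|Y_O^{\rm T}G[T,\vartheta]GY_j\|_2\le C\|\tilde Y^{\rm T}[\vartheta,\bar G]\tilde Y\|_2\le C\|Y_{j+1}^{\rm T}\bar GY_j\|_2 .$$

The last step uses (P2) once on each ring. This proves Eq. (12).

The $\bar g_j$ with even j are independent, as are those with odd j. Their means tend to zero by Proposition 6. Also $\|W_n\|_2^2\le CR$, and averaging $P_1^{1/4}$ over the plaquette of e gives a constant, by Eqs. (1) and (2). Iterating Eq. (11), we find

$$\mathbb EP_{n+1}^{1/4}\le CR\,[o(1)]^{n-1}+Ce^{-c\sqrt R}.$$

By (P1) and the Schwarz inequality, undoing the real shifts costs a square root and a factor $C^n$. By the resolvent identity and Eq. (2), removing the boundary ports costs another square root and a power of R. Since n is proportional to ln R, we conclude that, for small s and every k,

$$\max_{u\in\,{\rm boundary\ layer}}\mathbb E|G_B(e,u)|^s=O(R^{-k}). \tag{13}$$

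We finish with the finite-volume argument of Ref. 12. Let B⁺ be B enlarged by one layer, and suppose that B⁺ ⊂ X and e′ ∉ B⁺. Two resolvent identities give

$$G_X(e,e')=\sum G_B(e,u)\,T_{uu'}\,G_X(u',v')\,T_{v'v}\,G_{X\setminus B^+}(v,e'),$$

with u′,v′ ∈ B⁺∖B. Average the middle factor by Eq. (2). The outer factors are independent. Then expand

$$G_{X\setminus B^+}(v,e')=G_X(v,e')+\sum G_{X\setminus B^+}(v,w)\,T_{ww'}\,G_X(w',e').$$

In the variables of the plaquettes of v and w, $G_X(w',e')$ is a ratio of polynomials of bounded degree. All small positive and negative moments of such a polynomial are comparable to powers of its maximum. So the $L^{2s}$ and $L^s$ means of the ratio are comparable for small s. The Schwarz inequality and Eq. (2) thus remove the other factor.

For R fixed and large, Eq. (13) now gives

$$\mathbb E|G_X(e,e')|^s\le\tfrac12\max_{|v-e|\le R+2}\mathbb E|G_X(v,e')|^s .$$

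Iteration proves part (a). The same iteration works, with the same constants, on every periodic strip wide enough to contain B⁺.

### B. Lyapunov exponent and localization length

Let X exhaust the plane or the strip. By Fatou's lemma, almost surely a subsequence of $G_X\delta_e$ converges to an exponentially decaying solution of $(T-V)\varphi=\delta_e$. The decay rate c does not depend on M. We also have the identity

$$D^{\rm T}a(T-V)=(H-\Omega)D^{\rm T}. \tag{14}$$

For finitely supported p, solve (T−V)φ = Dp in this way. Then $\psi=(D^{\rm T}\varphi-p)/\Omega$ solves (H−Ω)ψ = p and decays at rate c.

Let ξ be any solution of the wave equation on the strip, and split it into left and right halves $\xi_\mp$. Take $p=(H-\Omega)\xi_+$. Then ξ is the sum of the solution $\xi_+-\psi$, which decays to the left, and the solution $\xi_-+\psi$, which decays to the right. By Oseledets' theorem, no Lyapunov exponent lies in (−c,c). This proves part (b).

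### C. Nature of the spectrum

The modulus $a_e$ multiplies the rank-one operator $v_ev_e^{\rm T}$ in H, where $v_e=D^{\rm T}\delta_e$. Its conditional law, given the other moduli, is absolutely continuous. By Eq. (14) and Fubini's theorem, almost surely the equation $(H-\Omega)\psi=v_e$ has an exponentially decaying solution for almost every Ω.

The Simon–Wolff theorem¹³ states that if $v_e\in{\rm Ran}(H-\Omega)$ for almost every Ω, then the spectral measure of $v_e$ is pure point for almost every value of the rank-one coupling. By spectral averaging, its eigenvalues avoid any prescribed null set. The corresponding eigenvectors are then multiples of these solutions ψ. The vectors $v_e$ span ℓ², because D has no kernel there. This completes the proof of the theorem.

### D. Comparison with the simulations and the RG prediction

By part (b), the scaled localization length $(M\gamma_{\min})^{-1}$ of Ref. 3 is at most 1/(cM), and so tends to zero at every frequency inside the band. The weak dependence on M seen there for Ω < 10 must therefore be a finite-size effect. The delocalized regime of Ref. 2 does not occur in this model.

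The assumption $W_\mu>0$ cannot be dropped, in view of the extended shear band of Ref. 3. Our proof gives no useful numerical bound on the localization length. It does not cover long-range correlated disorder or three dimensions.

## VI. SUMMARY

When both Lamé coefficients of the 2D staggered-grid medium are random, however weakly, there is no mobility edge. The conductance of an annulus tends to zero with its size, and the Green function decays exponentially. The localization length of a strip stays bounded as its width grows, and exponentially localized modes form a complete set.

## APPENDIX: THE RESONANT CELLS

We prove Lemma 2. Put k = ⌈ln²L⌉, and write A ≲ B for $A\le e^{k^C}B$.

### Construction

Use coordinates (x,y) along the original grid axes, with the black plaquettes at the integer points. Choose α so that the periodic sequence cos(qx+α) never vanishes. For a small constant β, set

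$$X(x)=\cos(qx+\alpha)\times\begin{cases}e^{-\beta x},&x\ge0,\\ e^{2\beta x},&x<0,\end{cases}\qquad Z(y)=\cos(qy+\alpha)e^{-2\beta|y|}.$$

In the manner of von Neumann and Wigner,¹⁴ define a medium V⁰ by

$$\mu=\mu^*,\qquad\frac{\Omega}{\lambda+2\mu}=-\frac{\Delta(XZ)}{XZ},$$

where Δ is the lattice Laplacian. For small β we have |V⁰−V\*| ≤ h. Let

$$\tilde X(x)=X(x)\sum_{0\le j<x}\frac1{X(j)X(j+1)} .$$

This is $O(e^{\beta x})$ and vanishes for x ≤ 0. The product $\tilde XZ$ solves the same scalar equation as XZ, but with the source $\varsigma=-\delta_{x0}Z/X(0)$.

At constant μ we have H∇P = −∇[(λ+2μ)ΔP] for any scalar P. Let ψ be the stress of ∇(XZ). Let Ξ be the stress of $\nabla(\tilde XZ)$, plus (λ+2μ)ς on the black A+B elements. Direct substitution gives

$$(T-V^0)\psi=0,\qquad(T-V^0)\Xi=p,\qquad\psi^{\rm T}p=-\Omega^2\sum Z^2 .$$

Here p is supported on the line x = 0, and |p| is comparable to |Z|.

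The *core* is the set |x|+|y| ≤ d, with d = ⌊L/8⌋. It is a square of the rotated lattice, and we call its corner (d,0) the *tip*. Put

$$\delta=e^{-2\beta d},\qquad\sigma=\delta e^{-k}.$$

Everywhere $|\psi\Xi|\le C$. Near the boundary of the core,

$$|\psi|\le C\delta^{1/2}e^{-c\,{\rm dist}(\cdot,\,{\rm tip})},\qquad|\Xi|\le C\delta^{-1/2}.$$

For each plaquette P of Λ, fix a translated and rotated core in Λ. Place it at distance at least k from P and from the boundary of Λ, with its tip within 3k of P. A *design* consists of a choice of P and of a root o in that core with $|p_o|\ge e^{-k}$. Let 𝒪 be the rest of Λ.

Choose the design uniformly. Let z and the $u_e$ be independent and uniform on [−h,h]. Set

$$V=V^0+\sigma u\ \text{ on the core},\qquad V=V^*+u+z\ \text{ on }\mathcal O,$$

and attach a port of strength σ at o. Closing the port gives the cell law, which has the stated support and density bound.

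### Upper bounds

Subtract a constant so that f vanishes somewhere in Λ. Let $\varphi(e)=(f_j\,(GY)_{ej})_j$, where j runs over the ports outside Λ. For a port l in Λ, the quantities $Q_l$ and $4\sigma_l\|\varphi(e_l)\|^2$ are comparable, up to the additive error

$$C({\rm osc}f)^2(1-|S_{ll}|^2).$$

Let φ⁰ be the same wave when V = V\*+i on Λ, and put $J=\max_\Lambda\|\varphi^0\|^2$. This depends only on f and the exterior.

For any filling of Λ, the resolvent identity gives

$$\sigma_l\|\varphi(e_l)\|^2\le L^CJ\sum_{e\in\Lambda}\sigma_l|G(e_l,e)|^2\le L^CJ\sum_{e\in\Lambda}{\rm Im}\,G(e,e). \tag{A1}$$

For a cell, cutting φ⁰ off just outside the core gives the sharper bound

$$\sigma\|\varphi(o)\|^2\le L^CJ(1+|z|^2)\sum_{e\in\mathcal O}\sigma|G(o,e)|^2. \tag{A2}$$

Now $|G(o,e)|^2=|\partial G(o,o)/\partial u_e|$. As $u_e$ varies, G(o,o) runs at most once along a circle inside the disk of radius 1/σ. The part of this circle in the disk of radius $\sigma^{-1/2}$ has length at most $2\pi\sigma^{-1/2}$. On the rest of it, $\kappa_o\le\sigma^{1/2}$. Hence

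$$\mathbb E\,\kappa_o\sigma\|\varphi(o)\|^2\le L^C\sigma^{1/2}J .$$

Also $\kappa_o(1-|S_{oo}|^2)\le4\sigma$. Since $\sigma\le e^{-cL}$, both Eq. (4) and Eq. (5) will follow from

$$\mathbb E\,\sigma\|\varphi(o)\|^2\gtrsim J. \tag{A3}$$

### Lower bound

By Eqs. (A2) and (1), and the bound $\int{\rm tr}_{\mathcal O}{\rm Im}\,G\,dz\le\pi|\mathcal O|$, the Cauchy average of σ‖φ(o)‖² over real z is at most $L^CJ$. Moreover, ln‖φ(o)‖ is subharmonic for Im z > 0. Let $1/C_0$ be the harmonic measure of [−h,h] seen from i. Then

$$\mathbb E_z\,\sigma\|\varphi(o)\|^2\ge L^{-C}J\,\big(\sigma\|\varphi(o)\|^2_{z=i}/J\big)^{C_0}. \tag{A4}$$

So we may take z = i, which makes 𝒪 absorbing.

Let G₀ be the Green function without the root port. By Eq. (2), rescaled, with probability at least 1/2 the core block of G₀ has norm at most $L^C/\sigma$ for every P. Fix such a u. We will find a design for which the root receives the wave.

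*Step 1: the incoming wave.* Take V = V\*+u+i on all of Λ. By the resolvent identity, the maximum of ‖φ‖² on Λ is at least $L^{-C}J$. Choose P where it is attained. Inserting the core changes the wave at P by a relative amount at most $L^Ce^{-ck}$, by Eq. (3) and screening across the absorbing layer around the core. So ‖φ‖² ≳ J at an element of P.

*Step 2: the emitted wave.* Define $\|v\|_*^2=\|v\|_{\mathcal O}^2+\sigma^{-1}\|v\|^2_{\rm core}$. Equation (1) and the bound on the core block give

$$|v^{\rm T}G_0v'|\le L^C\|v\|_*\|v'\|_* .$$

Cut ψ and Ξ off one layer outside the core, and restrict p to the core. Then

$$(T-V)\Xi=p+\tilde v,\qquad(T-V)\psi=w+v,$$

where w is the part of the second residual that lies in 𝒪 within k of the tip. These satisfy

$$\|\tilde v\|_*\le L^C\delta^{-1/2},\qquad\|w\|\le C\delta^{1/2},\qquad\|v\|_*\le L^Ce^{-ck}\delta^{1/2}.$$

Thus $v^{\rm T}G_0p=v^{\rm T}\Xi-v^{\rm T}G_0\tilde v=o(1)$. Since $(w+v)^{\rm T}G_0p=\psi^{\rm T}p$, we get $|w^{\rm T}G_0p|\ge c$.

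So there are an element e in the support of w and an element o with

$$|p_o||G_0(e,o)|\ge L^{-C}\delta^{-1/2}.$$

Because $|G_0(e,o)|\le L^C\sigma^{-1/2}$, this o satisfies $|p_o|\ge e^{-k}$ and is an allowed root. Attaching its port divides $G_0(e,o)$ by $1-i\sigma G_0(o,o)=O(L^C)$. Hence σ|G(e,o)|² ≳ 1.

By the nine-point rule, the wave within k of the tip is bounded by $C^k$ times its values on an L-shaped double row running a few layers outside the tip. We may therefore take e to be *deep*, meaning at distance at least 3 from the core and from the exterior of Λ.

*Step 3: resampling.* Resample the O(k²) variables $u_e$ in 𝒪 within 10k of P. For an entry Φ of G, or a vector of linear combinations of entries, let ⟨Φ⟩ = exp 𝔼 ln‖Φ‖ under this resampling.

In one variable, $\Phi=(\Phi_0+\Phi_1u_e)/(1+\gamma u_e)$ with |γ| ≤ 1. So the maxima of Φ and of its derivative are at most C times the geometric mean of Φ. Apply the first bound to each variable in turn, and the second to $\partial G(v,v')/\partial u_e=G(v,e)G(e,v')$. For any sources v, v′ and any resampled e, we get

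$$\max\|\Phi\|\lesssim\langle\Phi\rangle,\qquad\langle G(v,e)\rangle\langle G(e,v')\rangle\le C\langle G(v,v')\rangle. \tag{A5}$$

By Markov's inequality, any bounded number of entries are simultaneously ≳ their geometric means at some configuration.

Suppose e and e′ are distinct and deep, and $T_{ee'}\ne0$. Then ⟨G(e,e′)⟩ ≳ 1. To see this, give all their other neighbors a large fixed absorption. The Schur complement on {e,e′} then shows that |G(e,e′)| ≥ c. The determinant changes only by a bounded factor, and the cofactor is a polynomial of bounded degree, so the cofactor cannot be small throughout the allowed range.

The pairs with $T_{ee'}\ne0$ connect the deep elements near P by paths of length O(k). Step 2 and Eq. (A5) therefore give

$$\sqrt\sigma\,\langle\varphi(o)\rangle\gtrsim\langle\varphi(e)\rangle\quad\text{for every deep }e\text{ within }k\text{ of }P. \tag{A6}$$

*Step 4: the wave cannot stay on the boundary.* It remains to treat the case in which P is not deep. Shrink the square by one layer, again removing the black corners. Call the nodes of the smaller region *inner*, and the other nodes of Λ *outer*. We show that, near P, the geometric mean of $D^{\rm T}\varphi$ at an outer node is ≲ its largest value at nearby inner nodes.

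Let b be a black plaquette in the outermost row. Let b′ (white) and b″ (black) be the next two plaquettes in the row, going away from the nearest corner. Let x be the outer node shared by b and b′. Let y be the node of b diagonally opposite x. It is inner, and it belongs to neither b′ nor b″.

Let ϱ(e) be the maximum of $|D^{\rm T}G\delta_e|$ over the inner nodes within distance 10 of b. By Step 3 there are a large $\Gamma=e^{k^C}$ and a configuration at which

$$\varrho(e)|G(e,e')|\le\Gamma\varrho(e') \tag{A7}$$

for all elements e, e′ of Λ within distance 3 of b. We claim that $\varrho\ge\Gamma^{-40}$ for both elements of b.

Suppose not. Six elements contain y. So there is $\epsilon\in[\Gamma^{-40},\Gamma^{-20}]$ such that none of them has ϱ in (ε, Γ⁴ε]. Let 𝒵 be the set of those with ϱ ≤ ε. It contains an element of b. Put

$$v=\sum_{e\in\mathcal Z}D_{ey}\delta_e,\qquad\xi=D^{\rm T}Gv .$$

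Then ξ = O(ε) at the nearby inner nodes. Moreover (Gv)(e′) = O(1/Γ) for each e′ in b, b′, b″. There are two cases.

- If ϱ(e′) > Γ²ε, this follows directly from Eq. (A7).
- If ϱ(e′) ≤ Γ²ε, write
$$(Gv)(e')=(D^{\rm T}G\delta_{e'})(y)-\sum_{e\notin\mathcal Z}D_{ey}G(e,e').$$
The first term is at most Γ²ε, and Eq. (A7) bounds each of the others by 1/Γ.

Hence Dξ = v+VGv = v+O(1/Γ) on these three plaquettes. The vector v vanishes on b′ and b″. The two strains of b″ then force its outer nodes to be O(1/Γ), and the strain of b′ forces ξ(x) = O(1/Γ). But

$$2[\xi(y)-\xi(x)]=\sum_{e\in b}D_{ey}(D\xi)_e=\#(\mathcal Z\cap b)+O(1/\Gamma),$$

which is a contradiction. This proves the claim.

By Eq. (A5), ⟨φ⟩ on b is now controlled by the inner nodes. So are the strains of b, and hence its two outer nodes. At most three outer nodes per corner remain, and these follow in turn from the nine-point rule.

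Repeating this for a bounded number of layers and using Step 1, we find a deep element e with ⟨φ(e)⟩² ≳ J. Equation (A6) gives σ⟨φ(o)⟩² ≳ J.

There are only $L^C$ designs, and resampling preserves the law of u. Hence Eq. (A4) yields Eq. (A3), and Lemma 2 follows. ∎

---

¹ E. Abrahams, P. W. Anderson, D. C. Licciardello, and T. V. Ramakrishnan, Phys. Rev. Lett. **42**, 673 (1979).

² R. Sepehrinia, A. Bahraminasab, M. Sahimi, and M. R. Rahimi Tabar, Phys. Rev. B **77**, 014203 (2008).

³ R. Sepehrinia, M. R. Rahimi Tabar, and M. Sahimi, Phys. Rev. B **78**, 024207 (2008); arXiv:1308.1775.

⁴ S. E. Skipetrov and Y. M. Beltukov, arXiv:1803.10134.

⁵ X. Feng, P. Li, and W. Wu, arXiv:2609.14410.

⁶ M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993).

⁷ A. Figotin and A. Klein, Commun. Math. Phys. **180**, 439 (1996); A. Klein and A. Koines, Math. Phys. Anal. Geom. **7**, 151 (2004).

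⁸ OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder*, preprint (23 September 2026), github.com/openai/math.

⁹ A. C. D. van Enter, J. Stat. Phys. **48**, 943 (1987).

¹⁰ T. M. Liggett, R. H. Schonmann, and A. M. Stacey, Ann. Probab. **25**, 71 (1997).

¹¹ M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker, and G. Stolz, Invent. Math. **163**, 343 (2006).

¹² M. Aizenman, J. H. Schenker, R. M. Friedrich, and D. Hundertmark, Commun. Math. Phys. **224**, 219 (2001).

¹³ B. Simon and T. Wolff, Commun. Pure Appl. Math. **39**, 75 (1986).

¹⁴ J. von Neumann and E. Wigner, Phys. Z. **30**, 465 (1929).
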